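\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=(\alph*),leftmargin=*}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{\big\langle #1\big\rangle}

\begin{document}
\title{The Infrared Bound and the Goldstone Mode\\ for Weakly Interacting Lattice Bosons}
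\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We consider the Bose--Hubbard model in three or more dimensions, at fixed positive chemical potential and weak coupling. We prove that, in the symmetry broken phase, the static susceptibility of the Bose field at momentum $k$ lies between two multiples of $1/|k|^2$, and that the occupation number of the mode $k$ is at most a multiple of $T/|k|^2+1/|k|$. The constants are independent of the volume and of the coupling, and are uniform as the temperature $T$ tends to zero. So the Goldstone mode has no anomalous dimension. The proof does not use reflection positivity. It combines a Lee--Yang inequality with an exact representation of the Bose field as a positive random variable.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The model and the infrared problem}

Let $d\ge3$ and $X=\Z^d/L\Z^d$. Bosons that hop between neighbouring sites of $X$, repel each other on site with strength $U>0$, and have chemical potential $\mu$ are described by
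\begin{equation}\label{eqH}
H=\sum_{\av{x,y}}(a_x^*-a_y^*)(a_x-a_y)
 +\sum_{x\in X}\Big[\tfrac U2n_x(n_x-1)-\mu n_x-h(a_x+a_x^*)\Big]
\end{equation}
where $n_x=a_x^*a_x$. The field $h>0$ selects a phase for the condensate. It is to be removed after the infinite volume limit. Write $\av{\,\cdot\,}$ for the Gibbs state at temperature $T=1/\beta$, and set $Z=\Tr e^{-\beta H}$, $\rho=\av{n_x}$ and $m=\av{a_x}$. For $k\in\frac{2\pi}L\Z^d\cap(-\pi,\pi]^d$, set $\hat a_k=L^{-d/2}\sum_xe^{-\imath k\cdot x}a_x$ and
\begin{equation}\label{eqG}
G(k,t)=\tfrac1Z\Tr e^{-(\beta-t)H}\hat a_ke^{-tH}\hat a_k^*\qquad
\chi(k)=\int_0^\beta G(k,t)\,dt\qquad
\hat\gamma(k)=\av{\hat a_k^*\hat a_k}
\end{equation}
We call $\chi$ the \emph{static susceptibility} and $\hat\gamma$ the \emph{momentum distribution}.

Let $\varepsilon(k)=\sum_j2(1-\cos k_j)$. Bogoliubov's approximation \cite{Bog} predicts that, for $\mu>0$, $h\downarrow0$ and small $k$,
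\begin{equation}\label{eqPred}
\chi(k)\approx\frac1{2\varepsilon(k)}\qquad\qquad
\hat\gamma(k)\ \text{ is of order }\ \frac T{|k|^2}+\frac1{|k|}
\end{equation}
These singularities are produced by the Goldstone mode. In three dimensions the corrections to Bogoliubov's approximation are infrared divergent, so it is not obvious that the powers in \eqref{eqPred} survive when $k\to0$ at fixed $U$. Gavoret and Nozi\`eres \cite{GN} argued that they do. Renormalization group treatments, order by order in the running couplings, are given in \cite{Ben,CG}.

Balaban, Feldman, Kn\"orrer and Trubowitz began a nonperturbative study of the partition and correlation functions of weakly interacting lattice bosons. In \cite{BFKT} they follow a small field renormalization group flow until the effective chemical potential is almost of order one, while the coupling stays small. At that point the effective potential has a deep circular well, and the problem that remains is to control the massless fluctuations along the bottom of the well. In this paper we treat that problem for the Hamiltonian \eqref{eqH} with $\mu$ fixed and $U$ small, where the well is deep from the start. We make no small field approximation.

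An upper bound $\chi(k)\le C/|k|^2$ is called an \emph{infrared bound}. Such bounds were obtained by reflection positivity in \cite{FSS,DLS}. For lattice bosons that method applies to the hard core gas at half filling \cite{KLS,ALSSY}, where there is a particle--hole symmetry. For classical spin systems there are also low temperature expansions \cite{BO}. Condensation in the thermodynamic limit has recently been proven for the dilute hard sphere gas in \cite{OAI1,OAI2}, and companion papers obtain the leading order of the ground state depletion. Those results concern the zero mode and the total depletion. To our knowledge, no infrared bound was known, in the thermodynamic limit, for a Bose gas with a short range interaction and without reflection positivity.

\subsection{The Bose field as a random variable}\label{secIdea}

In the world line representation, $a_x$ is not a function of the configuration. It forces a world line to end. We prolong that world line along a long random route, and let the field $h$ absorb it at the far end. The density of the resulting measure is a random variable $\Psi\ge0$ with $\av\Psi=m$. Three observations then drive the proof.

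\begin{itemize}[leftmargin=*]
\item The routes for $a$ and for $a^*$ can be confined to disjoint subsets of the lattice. Then $\av{a\,a^*}$ is exactly the expectation of a product of two random variables, and is bounded by the second moment of $\Psi$.
\item The second moment of $\Psi$ is $\av{a\,a}$ plus terms in which two routes meet. By a Lee--Yang theorem, the truncated function $\av{a\,a}-m^2$ is negative semidefinite. So at nonzero momentum only the meetings matter.
\item The same Lee--Yang theorem applies to conditional measures. It bounds the contribution of the meetings by $|k|^{-2}$ times a power, smaller than one, of the constant that we are trying to estimate.
\end{itemize}

Several ingredients are taken from elsewhere. Routes that rarely meet in three dimensions are due to Benjamini, Pemantle and Peres \cite{BPP}, and we use a variant of the construction of H\"aggstr\"om and Mossel \cite{HM}. Second moments of averages over such routes were used to prove long range order in \cite{AMMSS,GS} and, for bosons, in \cite{OAI1,OAI2}. Lee--Yang theorems for quantum spins and for two component fields go back to \cite{SF,LS}. We deduce the one that we need from the theorem of Heilmann and Lieb \cite{HL}.

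\subsection{The main results}

\begin{theorem}\label{thmMain}
Let $d\ge3$, $\mu>0$ and $T_0>0$. There are constants $U_0,C>0$ such that the following hold whenever
\[
0<U\le U_0\qquad 0<T\le T_0\qquad 0<h\le1\qquad L\in12\,\mathbb N\qquad L\ge\tfrac{100}{hU}
\]
\begin{enumerate}
\item (Infrared bound) For all $k\ne0$,
\[
\chi(k)\le\frac C{|k|^2}\qquad\qquad
\hat\gamma(k)\le C\Big(\frac T{|k|^2}+\frac1{|k|}\Big)
\]
\item (Condensate) $\ \frac1{CU}\le\rho\le\frac CU\ $ and $\ 0\le\rho-m^2\le C$.
\item (Goldstone singularity) For all $k\ne0$,
\[
\chi(k)\ge\frac{1-CU}{2\,(\varepsilon(k)+h/m)}\qquad\qquad
\hat\gamma(k)\ge T\chi(k)-\tfrac12
\]
\end{enumerate}
\end{theorem}

The main point is the bound on $\chi$ in part (a). The rest follows from it by short arguments.

\begin{corollary}\label{corLimit}
Fix $0<U\le U_0$. Take a sequence of parameters as in Theorem \ref{thmMain} along which $h\to0$, the temperature tends to some $T\in[0,T_0]$, and $m$ and all $\av{a_x^*a_0}$ converge. Then the limits obey $m>0$ and
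\[
\av{a_x^*a_0}=m^2+\int_{(-\pi,\pi]^d}\frac{d^dk}{(2\pi)^d}\ e^{-\imath k\cdot x}\,\hat\gamma(k)
\]
with a nonnegative function $\hat\gamma$ that satisfies
\[
\frac{(1-CU)\,T}{2\varepsilon(k)}-\frac12\ \le\ \hat\gamma(k)\ \le\ C\Big(\frac T{|k|^2}+\frac1{|k|}\Big)
\]
In particular $\av{a_x^*a_0}\to m^2$ as $|x|\to\infty$.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item The condition on $L$ does not involve $T$. So ground states are included.
\item The order of $\chi(k)$ is determined at all temperatures $T\le T_0$, and that of $\hat\gamma(k)$, as $k\to0$, at all $0<T\le T_0$. We do not prove a lower bound of order $1/|k|$ on $\hat\gamma(k)$ at $T=0$, and we do not identify the coefficient of $1/|k|^2$.
\item The constants depend on $\mu$. The theorem does not cover the range of \cite{BFKT}, in which the bare chemical potential tends to zero with the coupling, nor the more general kinetic energies and interactions allowed there.
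\end{enumerate}
\end{remark}

\subsection{Outline}

\begin{itemize}[leftmargin=*]
\item \S\ref{secHist} sets up the world line representation and states the Lee--Yang inequality and the large field bounds. They are proven in Appendices \ref{appLY} and \ref{appLF}.
\item The routes and the random variable $\Psi$ are constructed in \S\ref{secRoutes}. The random sequence that steers the routes is built in Appendix \ref{appEta}.
\item In \S\ref{secTwo} we expand the second moment of $\Psi$ in the meetings of two routes.
\item In \S\ref{secBoot} we sum the expansion and prove Theorem \ref{thmMain} and Corollary \ref{corLimit}.
\end{itemize}
The hypotheses of Theorem \ref{thmMain} are in force throughout. The letters $C$ and $c$ denote positive constants that depend only on $d$, $\mu$ and $T_0$, and that may change from line to line. The number $U_0$ is chosen last.

\section{Histories}\label{secHist}

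Time runs over the circle $\R/\beta\Z$. Set $V(n)=(2d-\mu)n+\frac U2n(n-1)$.

\begin{definition}[History]\label{defHist}
\
\begin{enumerate}
\item An \emph{event} is a jump from a site to a neighbouring site, a birth at a site, or a death at a site. An \emph{arrival} at $x$ is a jump to $x$ or a birth at $x$. A \emph{departure} from $x$ is a jump from $x$ or a death at $x$.
\item A \emph{history} $\omega$ consists of finitely many events, at distinct times, and of integer valued occupation numbers $n_x(t)$. These increase by one at each arrival, decrease by one at each departure, and are otherwise constant. The measure $d\omega$ is counting measure on $n(0)$ and on the time ordered list of events, times Lebesgue measure on the ordered times.
\item The \emph{weight} $w(\omega)$ is zero if some occupation number is negative. Otherwise
\[
w(\omega)=h^{\#\text{births}+\#\text{deaths}}\ \Big[\prod_{\text{arrivals}}n\Big]\
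\exp\Big\{-\sum_x\int V(n_x(t))\,dt\Big\}
\]
where $n$ is the occupation number of the site just after the arrival.
\item The \emph{history of a set of sites} consists of their occupation numbers and of all events that involve at least one of them.
\end{enumerate}
\end{definition}

Expand $e^{-\beta H}$ in the off diagonal part of $H$. Each change of an occupation number between $n-1$ and $n$ gives a factor $\sqrt n$, and by periodicity there are as many such changes upwards as downwards. So $Z=\int w\,d\omega$. The quadratic growth of $V$ makes this expansion converge, also after the insertion of polynomials in the fields. We write $\av F=\frac1Z\int Fw\,d\omega$.

Inserting $a_x$ at time $t$ in the trace produces a \emph{forced death} at $v=(x,t)$. It carries no factor $h$ and its time is not integrated. Inserting $a_x^*$ produces a \emph{forced birth}, which counts as an arrival. We denote the corresponding integrals, divided by $Z$, by $\av{\psi_vF}$, $\av{\psi_v\psi_{v'}F}$ and $\av{\psi_v\psi^*_{v'}}$. In the last one the birth comes first if $v=v'$.

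We repeatedly use the following change of variables. Integrating over histories and summing over the ways to mark some events of given types is the same as integrating over the histories without those events and over the times of the marked events.

\begin{proposition}[Lee--Yang inequality]\label{propLY}
Let $X'\subset X$, and let $\xi$ be a finite family of forced births and deaths in $X'$ at distinct times. Denote by $Z(\xi)$, $Z(\xi;v)$ and $Z(\xi;v,v')$ the integrals of $w$ over the histories on $X'$ that have the forced events $\xi$ and additional forced deaths at the listed points. The times of these points are to differ from those of $\xi$. Then
\[
Z(\xi;v)\,Z(\xi;v')-Z(\xi)\,Z(\xi;v,v')
\]
is a positive semidefinite kernel in $v,v'$.
\end{proposition}

\begin{definition}[Cells]\label{defCells}
Fix an even integer $J$ and a constant $c_1>0$. Divide the time circle into $J$ \emph{slots} of length $s=\beta/J$, with endpoints in $s\Z$. A \emph{cell} is a pair consisting of a site and a slot. The weight is a product $w=\prod_\square w_\square$ over the cells. For a cell $\square$ at the site $x$, let $E_\square$ be the number of events in the slot that involve $x$, let $I_\square$ be the integral of $n_x$ over the slot, and set
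\[
\fa_\square=U(E_\square+I_\square)
\]
The cell is \emph{rich} if $n_x\ge c_1/U$ throughout the slot. It is \emph{poor} if $n_x<2c_1/U$ at some time in the slot. It may be both.
\end{definition}

\begin{proposition}[Large field bounds]\label{propLF}
We have $\frac1{CU}\le\rho\le\frac CU$. One can choose the constant $c_1$, and $J\ge100d$ with $c\le s\le1$, so that the following holds. For $v\in X\times s\Z$, set $\E_vF=U\av{\psi_v\psi_vF}$. Then, for every set $\cC$ of cells and all $0\le\lambda\le1/U$,
\[
\E_v\exp\Big\{\lambda\sum_{\square\in\cC}\fa_\square\Big\}\le Ce^{C\lambda|\cC|}\qquad\qquad
\E_v\,1\{\text{all cells of $\cC$ are poor}\}\le Ce^{-c|\cC|/U}
\]
\end{proposition}

\section{Routes and the Dressed Field}\label{secRoutes}

Fix $q\in\{3,4\}$. We place the fields at the points of the group
\[
\Gamma=(q\Z^d/L\Z^d)\times(2s\Z/\beta\Z)
\]
Its characters are $e_p(x,t)=\exp\{\imath p_0t+\imath\sum_jp_jx_j/q\}$. For $1\le j\le d$ we write $|p_j|$ for the distance from $p_j$ to $2\pi\Z$, and we set $|p|=\max_{1\le j\le d}|p_j|$. Norms of functions on $\Gamma$ refer to counting measure. The unit vectors of $\Z^d$ are $\mathbf e_1,\cdots,\mathbf e_d$.

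\begin{definition}[Networks]
A \emph{node} is a site all of whose coordinates are congruent to $1$ modulo $q$. The network $\cN$ consists of the sites that have at least $d-1$ coordinates congruent to $1$, together with the sites that are congruent to $\mathbf e_1+\cdots+\mathbf e_j$ for some $1\le j\le d$. Set $\cN'=-\cN$.
\end{definition}

Since $d\ge3$ and $q\ge3$, the sets $\cN$, $\cN'$ and $q\Z^d$ are pairwise disjoint. The next lemma is proven in Appendix \ref{appEta}.

\begin{lemma}\label{lemEta}
For each $0<\kappa\le\pi$ there is a stationary random sequence $(\eta_r)_{r\in\Z}$ with values in $\{0,1\}$ such that $\Sigma_n=\eta_{-n}+\cdots+\eta_{-1}$ obeys
\begin{enumerate}
\item $\mathbf P\big(\Sigma_n=y\ \big|\ \eta_0,\eta_1,\cdots\big)\le C(1+n)^{-3/4}$ for all $y$,
\item $\big|\mathbf E\big(e^{\imath\theta\Sigma_n}\ \big|\ \eta_0,\eta_1,\cdots\big)\big|\le Ce^{-c\kappa n}$ for $\frac\kappa2\le|\theta|\le\min\{\pi,\frac{3\kappa}2\}$.
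\end{enumerate}
The constants do not depend on $\kappa$.
\end{lemma}

\begin{definition}[Routes]\label{defRoute}
Fix $0<\kappa\le\pi$ and three distinct directions $j_0,j_1,j_2$. Set $\ell_*=\lceil1/(hU)\rceil$. Let $\eta$ and $\eta'$ be copies of the sequence of Lemma \ref{lemEta}, and let $\ell$ be uniform on $\{1,\cdots,\ell_*\}$, all three being independent. The \emph{route} from $v=(x,t)\in\Gamma$ starts at $x$ and makes one \emph{step} in each slot, beginning with the slot that starts at $t$. A step is a jump, a wait or a death.
\begin{itemize}[leftmargin=*]
\item The \emph{lead} consists of $d$ jumps, by $\mathbf e_1,\cdots,\mathbf e_d$. It ends at a node.
\item Then come the \emph{rounds} $r=0,\cdots,\ell-1$. Round $r$ consists of $q$ jumps by $\mathbf e_{j_1}$, followed by $q$ jumps by $\mathbf e_{j_2}$, followed by $q$ jumps by $\mathbf e_{j_0}$. The first $q$ jumps are replaced by waits if $\eta_r=0$, and the second $q$ if $\eta'_r=0$.
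\item Round $\ell$ consists of a single death.
\end{itemize}
A step is recorded with its slot, its sites, its position in the lead or round and, in rounds $r<\ell$, the values $\eta_r,\eta'_r$. The number $r$ is not recorded. So a step determines the site and time at which its lead or round began. We call this its \emph{base point}.
\end{definition}

A route stays in $\cN$, apart from its initial site. Its extent in each direction is less than $L/2$, but it may wind many times around the time circle. It makes at most $C$ steps at each value of the coordinate $x_{j_0}$.

Below, $A$ always denotes a nonempty set of steps that is contained in some route. Set
\[
g_A(v)=\mathbf P(\text{the route from $v$ contains $A$})\qquad\qquad
\Lambda_A=\begin{cases}\ell_*^2&\text{if $A$ contains a death}\\1&\text{otherwise}\end{cases}
\]

\begin{lemma}\label{lemRoutes}
There are numbers $P_A\ge\max_vg_A(v)$ such that
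\begin{enumerate}
\item for all sufficiently small $\delta>0$ and all $v\in\Gamma$,
\[
\sum_A\delta^{|A|}\Lambda_AP_A^2\le C\delta|\Gamma|\qquad\qquad
\sum_A\delta^{|A|}\Lambda_A\,g_A(v)^2\le C\delta
\]
\item $g_A=\sum_{R=1,2,4,\cdots}g_{A,R}$, where $\|g_{A,R}\|_1\le RP_A$, $\ \|g_{A,R}\|_2^2\le CR^{-1/2}P_A^2\ $ and
\[
\Big|\sum_vg_{A,R}(v)\,e_p(v)\Big|\le CRe^{-c\kappa R}P_A\qquad\text{if }\tfrac\kappa2\le|p_{j_1}|\le\tfrac{3\kappa}2
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Order the base points of the steps of $A$ along the direction $j_0$. Start a route at the first of them, and let $\mathcal E_A$ be the event that $\eta,\eta'$ are, from there on, compatible with $A$. No condition is put on $\ell$. Set $P_A=\Lambda_A^{-1/2}\,\mathbf P(\mathcal E_A)$. If $A$ contains a death, then $A$ and $v$ determine $\ell$, and this costs the factor $1/\ell_*=\Lambda_A^{-1/2}$. So $g_A\le P_A$, by stationarity.

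(a) Fix the first base point, the gaps $n_1,\cdots,n_i\ge1$ between the successive rounds used by $A$, and the set of positions used in each of these rounds. The lead counts as round $-1$. For sets $A$ with these data, the events $\mathcal E_A$ are disjoint. Each of them prescribes the sums of $\eta$ and of $\eta'$ over every gap. Apply Lemma \ref{lemEta}.a to one gap after another, conditioning on the later rounds. This gives $\mathbf P(\mathcal E_A)\le\prod_{\nu=1}^iCn_\nu^{-3/2}$, and hence the same bound on $\sum\mathbf P(\mathcal E_A)^2$.

The sum of $\delta^{\#\text{positions}}$ over the nonempty sets of positions in one round is at most $C\delta$. There are at most $C|\Gamma|$ first base points. So the first sum is at most
\[
C\delta|\Gamma|\sum_{i\ge0}\Big(C\delta\sum_{n\ge1}n^{-3/2}\Big)^i\le C\delta|\Gamma|
\]
For the second sum, replace the choice of the first base point by one more gap, measured from $v$.

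(b) If $A$ contains a step of the lead, then $g_A$ is supported at one point, and we take $g_{A,1}=g_A$. Otherwise, let $g_A^{(n)}$ be the part of $g_A$ in which the first base point begins round $n$. Then $v$ is determined by $n$ and by the sums $\Sigma_n,\Sigma'_n$ of $\eta,\eta'$ over the preceding $n$ rounds. By Lemma \ref{lemEta},
\[
\|g_A^{(n)}\|_1\le P_A\qquad
\|g_A^{(n)}\|_\infty\le C(1+n)^{-3/2}P_A\qquad
\Big|\sum_vg^{(n)}_A(v)\,e_p(v)\Big|\le Ce^{-c\kappa n}P_A
\]
Let $g_{A,R}$ be the sum of the $g_A^{(n)}$ with $R\le1+n<2R$. They have disjoint supports.
\end{proof}

\begin{definition}[Dressed field]\label{defPsi}
Let $\omega$ be a history without forced events and with $w(\omega)>0$. Let $\gamma$ be a route from $v$, and let $|\gamma|$ be the number of its jumps and deaths. A \emph{timing} of $\gamma$ in $\omega$ assigns to each of these an event of $\omega$ of the same type, at the same sites and in the same slot. Delete these events and lower the occupation numbers by one along the resulting trajectory. This gives a history $\omega-\gamma$ with a forced death at $v$. Set
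\[
\Psi_v(\omega)=\mathbf E_\gamma\Big[s^{-|\gamma|}\sum_{\text{timings}}\frac{w(\omega-\gamma)}{w(\omega)}\Big]
\qquad\qquad
\Psi(f)=\sum_{v\in\Gamma}f(v)\Psi_v
\]
\end{definition}

\begin{lemma}\label{lemPsi}
\
\begin{enumerate}
\item If $F\ge0$ depends only on the history of $\cN'$, then $\av{\Psi_vF}=\av{\psi_vF}$.
\item If $f$ is a character of $\Gamma$, then
$\ \big|\sum_{v,v'}f(v)\overline{f(v')}\av{\psi_v\psi^*_{v'}}\big|\le\Av{|\Psi(f)|^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Change variables from $\omega$ and the timing to $\omega-\gamma$ and the $|\gamma|$ times. Adding a trajectory to a history of positive weight always gives a history of positive weight. So each time is integrated freely over its slot, and this cancels $s^{-|\gamma|}$. The history of $\cN'$ is not changed.

(b) The map $(x,t)\mapsto(-x,-t)$ preserves $\Gamma$ and $w\,d\omega$, and exchanges births and deaths. Let $\Psi^*_{v'}$ be the image of $\Psi_{-v'}$ under this map. Its routes $\gamma^*$ begin with a birth, run through $\cN'$ and end at $v'$.

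Outside the networks, $\gamma$ uses only the cell just after $v$, and $\gamma^*$ uses only the cell just before $v'$. These are different cells, because the times in $\Gamma$ are even multiples of $s$. So $\gamma$ and $\gamma^*$ have no cell in common. The arrival factor of the forced birth is the occupation number of $\omega$ at $v'$, whether or not $\gamma$ is removed. This is also true for $v=v'$, since the birth comes first. Hence
\[
\frac{w(\omega-\gamma-\gamma^*)}{w(\omega)}=\frac{w(\omega-\gamma)}{w(\omega)}\ \frac{w(\omega-\gamma^*)}{w(\omega)}
\]
and, as in part (a), $\av{\psi_v\psi^*_{v'}}=\av{\Psi_v\Psi^*_{v'}}$. Since $\overline{f(-v)}=f(v)$, the random variables $\Psi^*(\bar f)$ and $\Psi(f)$ have the same law. Now use the Cauchy--Schwarz inequality.
\end{proof}

\section{Two Routes --- The Second Moment}\label{secTwo}

\begin{definition}[Meetings]
A \emph{meeting} is a pair $\pi=(\sigma,\sigma')$ of steps that lie in the same slot and have a site in common. Its cells are the at most three cells used by $\sigma$ and $\sigma'$. We write $w_\pi$ for the product of their weights and $\fa_\pi$ for the sum of their $\fa_\square$'s.

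A \emph{pattern} is a nonempty set $S$ of meetings whose first components form a subset $S^1$ of a route, and whose second components form a subset $S^2$ of a route. Set $\Lambda_S=(\Lambda_{S^1}\Lambda_{S^2})^{1/2}$. The pattern is \emph{interior} if all of its cells are at sites of $\cN$.
\end{definition}

\begin{remark}\label{remPattern}
\begin{enumerate}
\item Two steps of one route that lie in the same slot are at least $J\ge100d$ steps apart, and hence more than ten sites apart in the direction $j_0$. So distinct meetings of a pattern have disjoint cells, and $|S^1|=|S^2|=|S|$.
\item A step belongs to at most $C$ meetings. So, for any numbers $x_A\ge0$,
\[
\sum_S\delta^{|S|}\Lambda_S\,x_{S^1}x_{S^2}\le\sum_A(C\delta)^{|A|}\Lambda_A\,x_A^2
\]
\item Let $(x,t)\in\Gamma$. The sites $x$ and $x+\mathbf e_1$ are used only by the first two steps of routes that start at the site $x$. First and second steps lie in slots of different parity. So if $S$ is not interior, then $g_{S^1}$ and $g_{S^2}$ are supported at one and the same point.
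\end{enumerate}
\end{remark}

For a step $\sigma$ and a time $t$ in its slot, let $\omega+\sigma_t$ be obtained from $\omega$ by adding, in that slot, one particle that performs $\sigma$ at time $t$. The \emph{reverse} of a jump is the opposite jump, and the reverse of a death is a birth. If $\omega$ has the reverse of $\sigma$ at time $t$, the two events cancel. For a meeting $\pi=(\sigma,\sigma')$ set, with $0/0=0$,
\begin{equation}\label{eqWtilde}
\begin{split}
W_\pi(t,t')&=\frac{w_\pi(\omega+\sigma_t)\ w_\pi(\omega+\sigma'_{t'})}{w_\pi(\omega+\sigma_t+\sigma'_{t'})}\\
\tilde w_\pi(\omega)&=\frac1{s^2}\iint W_\pi(t,t')\,dt\,dt'+\frac1{s^2}\sum_tW_\pi(t,t)
\end{split}
\end{equation}
The sum is present only if $\sigma$ and $\sigma'$ are the same jump or are both deaths. It runs over the times, in the slot, of the reverse events of $\omega$. Observe that $\tilde w_\pi$ can be nonzero when an occupation number is $-1$, but not when one is smaller than that.

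\begin{lemma}\label{lemExpand}
If $F\ge0$ depends only on the history of $\cN'$, then
\[
\av{\Psi_v\Psi_{v'}F}=\av{\psi_v\psi_{v'}F}+\sum_Sg_{S^1}(v)\,g_{S^2}(v')\ \cT_S(v,v';F)
\]
whenever the integrals on the right converge absolutely. Here
\[
\cT_S(v,v';F)=\frac1Z\int F\ \prod_{\pi\in S}(\tilde w_\pi-w_\pi)\prod_{\square\text{ not a cell of }S}w_\square\ \ d\omega
\]
and the integral is over the histories with forced deaths at $v$ and $v'$.
\end{lemma}

\begin{proof}
Fix the two routes $\gamma,\gamma'$. We have to integrate
\[
s^{-|\gamma|-|\gamma'|}\ F\ \frac{w(\hat\omega-\gamma)\,w(\hat\omega-\gamma')}{w(\hat\omega)}
\]
over $\hat\omega$, and to sum over both timings. Change variables to $\omega=\hat\omega-\gamma-\gamma'$. An event of $\hat\omega$ that is used by one timing disappears, and its time is integrated over the slot. An event that is used by both timings becomes a marked reverse event of $\omega$.

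In a cell that is used by at most one route, the quotient of weights is $w_\square(\omega)$. So the time of a step that is not in a meeting integrates to $s$. The cells and times of a meeting $\pi$ give $\tilde w_\pi(\omega)$. Write $\tilde w_\pi=w_\pi+(\tilde w_\pi-w_\pi)$ and expand. The pattern $S$ occurs exactly when $S^1\subset\gamma$ and $S^2\subset\gamma'$. Finally average over the independent routes $\gamma,\gamma'$.
\end{proof}

Next, we condition on the network $\cN$. Let $\xi$ be the family of jumps between $\cN$ and $X\setminus\cN$. Viewed from $X'=X\setminus\cN$, it is a family of forced births and deaths, and $Z(\xi)>0$ because $h>0$. With the notation of Proposition \ref{propLY}, set
\begin{equation}\label{eqPhiY}
\Phi_v=\frac{Z(\xi;v)}{Z(\xi)}\qquad\quad
Y_{vv'}=\frac{Z(\xi;v,v')}{Z(\xi)}\qquad\quad
Y(\varphi,\varphi')=\sum_{v,v'\in\Gamma}\varphi(v)\overline{\varphi'(v')}\,Y_{vv'}
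\end{equation}
Given $\xi$, the weight is a product of a factor for $\cN$ and a factor for $X'$. So
\begin{equation}\label{eqCond}
\av{\psi_vF}=\av{\Phi_vF}\qquad\qquad\av{\psi_v\psi_{v'}F}=\av{Y_{vv'}F}
\end{equation}
if $F$ depends only on the history of $\cN$.

\begin{proposition}\label{propDom}
For each pattern $S$ there is a function $O_S\ge0$ of the history such that
\begin{enumerate}
\item $\big(\E_vO_S^{16}\big)^{1/16}\le(CU)^{|S|}\Lambda_S$ for all $v\in\Gamma$,
\item $|\cT_S(v,v';F)|\le\av{\psi_v\psi_{v'}O_SF}$ if $F\ge0$ depends only on the history of $\cN'$,
\item if $S$ is interior, then $O_S$ depends only on the history of $\cN$, and
\[
\Big|\sum_{v,v'}\varphi(v)\overline{\varphi'(v')}\ \cT_S(v,v';1)\Big|\le\Av{O_S\,|Y(\varphi,\varphi')|}
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a history $\omega$ that contributes to $\cT_S$. Call $\pi\in S$ \emph{regular} if all of its cells are rich. Set $\Lambda_\pi=\ell_*^2$ if both steps of $\pi$ are deaths, and $\Lambda_\pi=1$ otherwise. Then $\prod_{\pi\in S}\Lambda_\pi\le\Lambda_S$.

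\smallskip\noindent\emph{Step 1: The weight of one meeting.}\ \
We list the factors of $W_\pi$.
\begin{itemize}[leftmargin=*]
\item An arrival of $\omega$ with factor $n$ contributes $\frac{(n+1)^2}{n+2}$ if both added particles are at that site, and $n$ otherwise.
\item The potential is $V(n)-U$ where both added particles are present, and $V(n)$ elsewhere.
\item In the integral in \eqref{eqWtilde}, the arrival of an added particle contributes $1$ or $\frac{n+1}{n+2}$.
\item In the sum in \eqref{eqWtilde}, the factor of the reverse event is absent, and we divide by the factor of the forward event.
\end{itemize}
Let $\pi$ be regular. In the integral, $|\log(W_\pi/w_\pi)|\le CU(1+\fa_\pi)$. In the sum, there are at most $\fa_\pi/U$ terms. In each of them $W_\pi/w_\pi$ is at most $CU^2e^{C\fa_\pi}$ for a jump and at most $Ch^{-2}Ue^{C\fa_\pi}$ for a death. Hence
\begin{equation}\label{eqReg}
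|\tilde w_\pi-w_\pi|\le CU\Lambda_\pi\,e^{C\fa_\pi}\,w_\pi
\end{equation}
If $\pi$ is not regular, let $w_\pi^\uparrow$ be $w_\pi$ evaluated after all occupation numbers in the cells of $\pi$ have been raised by one. As $\frac{(n+1)^2}{n+2}\le n+1$, the same list gives
\begin{equation}\label{eqIrreg}
|\tilde w_\pi-w_\pi|\le\tilde w_\pi+w_\pi\le CU^{-1}\Lambda_\pi\,e^{C\fa_\pi}\,w^\uparrow_\pi
\end{equation}

\smallskip\noindent\emph{Step 2: Borrowing particles.}\ \
We now supply the extra particles that $w_\pi^\uparrow$ requires. For each $\pi\in S$, fix a node $z_\pi$ within distance $C$ of $\pi$. A \emph{donor at radius $r$} is a node $z_\pi+q(y_1\mathbf e_{j_1}+y_2\mathbf e_{j_2})$, with $|y_1|,|y_2|\le r$, that is rich in the slot of $\pi$ and in the two adjacent slots. Set $r_\pi=0$ if $\pi$ is regular. Otherwise let $r_\pi$ be the smallest $1\le r<\ell_*$ for which there is a donor, and $r_\pi=\ell_*$ if there is none.

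If $1\le r_\pi<\ell_*$, choose a donor by a fixed rule. For each site of $\pi$, move one particle from the donor to that site during the slot before $\pi$, and move it back during the slot after $\pi$. Use a fixed self avoiding path in $\cN$, extended by one site if the target is not in $\cN$. Choose it of length at most $Cr_\pi$ and within distance $C$ of the plane of the donors. Choose the ordered times of the jumps uniformly. If $r_\pi=\ell_*$, create the particles by births in the slot before $\pi$ instead, and remove them by deaths in the slot after $\pi$, again at uniform times.

Call the resulting history $\omega^\sharp$. All cells that were inspected or changed on behalf of $\pi$ lie in a set $B_\pi(r_\pi)$ of at most $C(1+r_\pi^2)$ cells, which depends only on $\pi$ and $r_\pi$. On it, the coordinate $x_{j_0}$ differs by at most $C$ from that of $\pi$. Therefore
\begin{equation}\label{eqOverlap}
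\text{each cell belongs to at most $C$ of the sets $B_\pi(r_\pi)$, $\pi\in S$}
\end{equation}
So each occupation number changes by at most $C$, and each cell gains at most $C$ events. Particles are taken only from rich cells. Consequently $\omega^\sharp$ has no negative occupation numbers. A cell that is not rich in $\omega$ is poor in $\omega^\sharp$. So $B_\pi(r_\pi)$ contains at least $r_\pi^2$ cells that are poor in $\omega^\sharp$.

Compare $w(\omega^\sharp)$ with the product of the $w^\uparrow_\pi$, over the meetings that are not regular, and of the weights $w_\square(\omega)$ of all other cells. New arrivals have factors at least one. Old arrival factors do not decrease, except at donors, where each is multiplied by at least $1-CU$. The potential changes by at most $C(1+Un)$. So each changed cell loses at most a factor $e^{-C(1+\fa_\square)}$. In addition, a meeting with $r_\pi=\ell_*$ loses a factor that is at least $h^6\ge r_\pi^{-6}$.

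\smallskip\noindent\emph{Step 3: Change of variables.}\ \
Once the $r_\pi$'s and the donors are given, $\omega$ and the new times can be recovered from $\omega^\sharp$ by marking the new events. For one meeting with $r_\pi=r\ge1$ there are at most $Cr^2$ possible donors and at most $Cr$ new events. The density of their times is at most $(Cr)^{Cr}$. A new event in the cell $\square$ can be marked in at most $E_\square\le U^{-1}e^{\fa_\square}$ ways. Together with \eqref{eqReg} and \eqref{eqIrreg}, this shows that the absolute value of the measure in $\cT_S$ is carried by $\omega\mapsto\omega^\sharp$ to a measure that is at most $\frac1ZO_S\,w\,d\omega^\sharp$, where
\[
O_S=\Lambda_S\prod_{\pi\in S}\ \sum_{r=0}^{\ell_*}b(r)\,
\exp\Big\{C\sum_{\square\in B_\pi(r)}(1+\fa_\square)\Big\}\
1\{B_\pi(r)\text{ has at least $r^2$ poor cells}\}
\]
with $b(0)=U$ and $b(r)=(r/U)^{Cr}$ for $r\ge1$.

The history of $\cN'$ has not been changed. This proves (b). If $S$ is interior, then the whole construction takes place in $\cN$ and leaves $\xi$ unchanged. In that case we first integrate over the history of $X\setminus\cN$ and sum over $v,v'$, which gives $Z(\xi)Y(\varphi,\varphi')$, and only then take absolute values. This proves (c).

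\smallskip\noindent\emph{Step 4: Moments.}\ \
Expand the product in $O_S$ and fix the numbers $r_\pi$. By \eqref{eqOverlap}, the characteristic functions require at least $c\sum r_\pi^2$ distinct poor cells, among at most $C\sum(1+r_\pi^2)$ given cells. Sum over the set of poor cells, and apply the Cauchy--Schwarz inequality and Proposition \ref{propLF}. Then sum over the $r_\pi$'s with Minkowski's inequality. The result is
\[
\big(\E_vO_S^{16}\big)^{1/16}\le C\Lambda_S\Big[\sum_{r\ge0}b(r)\,e^{C(1+r^2)-cr^2/U}\Big]^{|S|}
\]
For small $U$, the terms with $r\ge1$ add up to at most $U$. This proves (a).
\end{proof}

The functions $O_S$ grow at most exponentially in the $\fa_\square$'s. So, in the finite volume $X$, all integrals below converge absolutely.

\section{The Infrared Bound}\label{secBoot}

For $f,\varphi:\Gamma\to\mathbb C$, set
\[
\cK(f)=\Av{|\Psi(f)|^2}-\sum_{v,v'}f(v)\overline{f(v')}\av{\psi_v\psi_{v'}}
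\qquad\qquad
Q(\varphi)=2|\Phi(\varphi)|^2-Y(\varphi,\varphi)
\]
where $\Phi(\varphi)=\sum_v\varphi(v)\Phi_v$. The form $\cK$ depends on the parameters $\kappa,j_0,j_1,j_2$ of the routes. The random form $Q$ does not. By Proposition \ref{propLY} with $X'=X$ and $\xi=\emptyset$,
\begin{equation}\label{eqNeg}
\sum_{v,v'}f(v)\overline{f(v')}\av{\psi_v\psi_{v'}}\le0\qquad\text{if }\sum_vf(v)=0
\end{equation}

\begin{lemma}\label{lemQ}
\
\begin{enumerate}
\item $Q$ is positive semidefinite, and $|Y(\varphi,\varphi')|^2\le Q(\varphi)\,Q(\varphi')$.
\item If $\sum_vf(v)=0$, then $\av{Q(f)}\le2\cK(\check f)$, where $\check f(x,t)=f(-x,t)$.
\item $U\av{Q(\varphi)}\le C\|\varphi\|_1^2$, and for every interior pattern $S$,
\[
U\av{O_S\,Q(\varphi)}\le(CU)^{|S|}\Lambda_S\ \big(U\av{Q(\varphi)}\big)^{7/8}\,\|\varphi\|_1^{1/4}
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Proposition \ref{propLY}, $Y$ is the difference of the positive semidefinite forms $|\Phi|^2$ and $|\Phi|^2-Y$. Their sum is $Q$.

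(b) Let $\Psi'$ be the image of $\Psi$ under $x\mapsto-x$. Its routes run through $\cN'$. By the mirror image of Lemma \ref{lemPsi}.a and by \eqref{eqCond}, $\Phi_v$ is the conditional expectation of $\Psi'_v$ given the history of $\cN$. Denote the left hand side of \eqref{eqNeg} by $B$. Then $\av{Y(f,f)}=B$ and
\[
\av{Q(f)}\le2\Av{|\Psi'(f)|^2}-B=2\cK(\check f)+B\le2\cK(\check f)
\]

(c) Let $F=1$ or $F=O_S^8$. Both depend only on the history of $\cN$. So $\av{F\Phi_v^2}\le\av{F\Psi_v'^2}$. Apply the mirror images of Lemma \ref{lemExpand} and Proposition \ref{propDom}.a,b, and the Cauchy--Schwarz inequality for $\E_v$. With $\check v$ the mirror image of $v$,
\[
U\av{F\Phi_v^2}\le(\E_vF^2)^{1/2}\Big[C+\sum_{\tilde S}(CU)^{|\tilde S|}\Lambda_{\tilde S}\ g_{\tilde S^1}(\check v)\,g_{\tilde S^2}(\check v)\Big]\le C(\E_vF^2)^{1/2}
\]
by Remark \ref{remPattern}.b and Lemma \ref{lemRoutes}.a. Since $Y_{vv}\ge0$ and $Q^{1/2}$ is a seminorm, $Q(\varphi)^{1/2}\le\sqrt2\sum_v|\varphi(v)|\Phi_v$. Hence $U\av{FQ(\varphi)}\le C(\E_vF^2)^{1/2}\|\varphi\|_1^2$. The case $F=1$ is the first claim. The second follows from the case $F=O_S^8$, Proposition \ref{propDom}.a and $\av{O_SQ}\le\av Q^{7/8}\av{O_S^8Q}^{1/8}$.
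\end{proof}

The kernel of $\av Q$ is invariant under translations by $\Gamma$. Its Fourier transform is $\hat Q(p)=\av{Q(e_p)}/|\Gamma|\ge0$. Set
\[
M=U\max_{|p|>0}\ |p|^2\,\hat Q(p)
\]
This number is finite, because $\Gamma$ is finite.

\begin{proposition}\label{propBoot}
Let $|p|>0$. Choose the routes with $\kappa=|p|=|p_{j_1}|$. Then
\[
\cK(e_p)\le C\,|\Gamma|\ \frac{1+M^{7/8}}{|p|^2}
\]
Furthermore $M\le C$.
\end{proposition}

\begin{proof}
Let $\varphi=e_p\,g_{A,R}$. Then
\[
U\av{Q(\varphi)}=\frac1{|\Gamma|}\sum_{p'}U\hat Q(p')\ \Big|\sum_vg_{A,R}(v)\,e_{p-p'}(v)\Big|^2
\]
Where $|p'|>\kappa/2$, use $U\hat Q(p')\le4M/\kappa^2$ and Parseval's identity. Where $|p'|\le\kappa/2$, the last bound of Lemma \ref{lemRoutes}.b applies to $p-p'$. There we also use $\frac1{|\Gamma|}\sum_{p'}U\hat Q(p')\le C$, which is Lemma \ref{lemQ}.c for a function supported at one point. So
\[
U\av{Q(\varphi)}\le CP_A^2\Big[\frac M{\kappa^2}R^{-1/2}+R^2e^{-c\kappa R}\Big]
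\]
As $\|\varphi\|_1\le RP_A$, Lemma \ref{lemQ}.c gives, for interior $S$,
\[
U\av{O_SQ(\varphi)}\le(CU)^{|S|}\Lambda_SP_A^2\Big[\Big(\frac M{\kappa^2}\Big)^{7/8}R^{-3/16}+R^2e^{-c\kappa R}\Big]
\]
Take square roots and sum over $R=1,2,4,\cdots$. Since $\kappa\le\pi$,
\[
U\av{O_SQ(e_p\,g_A)}\le(CU)^{|S|}\Lambda_SP_A^2\ \frac{1+M^{7/8}}{\kappa^2}
\]
By Proposition \ref{propDom}.c and Lemma \ref{lemQ}.a, the term $S$ of Lemma \ref{lemExpand} therefore contributes at most
\[
\frac1U\,(CU)^{|S|}\Lambda_S\,P_{S^1}P_{S^2}\ \frac{1+M^{7/8}}{\kappa^2}
\]
to $\cK(e_p)$. If $S$ is not interior, the same bound follows from Remark \ref{remPattern}.c and Proposition \ref{propDom}.a,b. By Remark \ref{remPattern}.b and Lemma \ref{lemRoutes}.a,
\[
\sum_S(CU)^{|S|}\Lambda_SP_{S^1}P_{S^2}\le CU|\Gamma|
\]
This proves the first claim.

The function $\check e_p$ is a character with the same $|p_j|$'s as $e_p$. So Lemma \ref{lemQ}.b gives $|p|^2\hat Q(p)\le C(1+M^{7/8})$ for every $p$ with $|p|>0$. Hence $M\le CU(1+M^{7/8})$, and $M\le C$.
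\end{proof}

\begin{proof}[Proof of Theorem \ref{thmMain}]
(a) Let $k\ne0$. Since $k=4k-3k$, we may choose $q\in\{3,4\}$ so that the character $f(x,t)=e^{-\imath k\cdot x}=e_p(x,t)$ of $\Gamma$ has $|p|\ge c|k|$. By Lemma \ref{lemPsi}.b, \eqref{eqNeg} and Proposition \ref{propBoot},
\[
\frac{|\Gamma|}{q^d}\sum_{i=0}^{J/2-1}\ \sum_{k'\equiv k\bmod2\pi/q}G(k',2is)
=\sum_{v,v'}f(v)\overline{f(v')}\av{\psi_v\psi^*_{v'}}\le\cK(f)\le\frac{C|\Gamma|}{|k|^2}
\]
Each $G(k',t)$ is a sum of exponentials in $t$ with nonnegative coefficients. So it is nonnegative and convex. Also $G(k,0)=G(k,\beta)+1$. The trapezoidal rule now gives
\[
\chi(k)\le2s\sum_{i=0}^{J/2-1}G(k,2is)\le\frac C{|k|^2}
\]

The passage from $\chi$ to $\hat\gamma$ is standard \cite{FB,DLS}. Write $G(k,t)=\int\frac{E\,e^{-tE}}{1-e^{-\beta E}}\,d\nu(E)$ with $\nu\ge0$. Then
\[
\int d\nu=\chi(k)\qquad
\int E\coth\tfrac{\beta E}2\ d\nu=2\hat\gamma(k)+1\qquad
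\int E^2d\nu=\Av{[\hat a_k,[H,\hat a_k^*]]}
\]
The double commutator is $\varepsilon(k)-\mu+2U\rho\le C$. Since $2T\le E\coth\frac{\beta E}2\le2T+|E|$,
\begin{equation}\label{eqFB}
2T\chi(k)\le2\hat\gamma(k)+1\le2T\chi(k)+\sqrt{C\chi(k)}
\end{equation}
This completes the proof of (a), and gives the second bound of (c).

(b) The bounds on $\rho$ are in Proposition \ref{propLF}. Define $\chi^c(0)$ and $\hat\gamma^c(0)$ as in \eqref{eqG}, with $\hat a_0-\av{\hat a_0}$ in place of $\hat a_k$. They also obey \eqref{eqFB}. Let $W(h,h')$ be the logarithm of the partition function when deaths have the factor $h$ and births have the factor $h'$. It depends only on $hh'$. So $h'\partial_h\partial_{h'}W=\partial_hW+h\partial_h^2W$. By Proposition \ref{propLY}, $\partial_h^2W\le0$ at $h'=h$. Therefore $\chi^c(0)\le m/h\le CL$, and
\begin{equation}\label{eqZero}
L^{-d}\,\hat\gamma^c(0)\le CL^{1-d}
\end{equation}
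Since $d\ge3$, part (a) now gives $0\le\rho-m^2=L^{-d}\hat\gamma^c(0)+L^{-d}\sum_{k\ne0}\hat\gamma(k)\le C$.

(c) We use Bogoliubov's inequality. It is the Cauchy--Schwarz inequality, for the scalar product that defines $\chi$, applied to $\hat a_k^*$ and $[H,D]$, where $D=\sum_xe^{\imath k\cdot x}n_x$. It reads
\[
L^dm^2=\big|\av{[\hat a_k,D]}\big|^2\le\chi(k)\,\Av{[[D^*,H],D]}\le\chi(k)\,L^d\big(2\rho\,\varepsilon(k)+2hm\big)
\]
By part (b), $1-CU\le m^2/\rho\le1$. The claim follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corLimit}]
The function $\av{a_x^*a_0}-m^2$ is the Fourier transform of the measure $L^{-d}\hat\gamma^c(0)\delta_0+L^{-d}\sum_{k\ne0}\hat\gamma(k)\delta_k$. Since $h\to0$, we have $L\to\infty$, and the first term tends to zero by \eqref{eqZero}. By Theorem \ref{thmMain}.a, the second term gives mass at most $Cr^{d-2}$ to the ball of radius $r$ about the origin. So its limit has no atom there. Away from the origin, the bounds of Theorem \ref{thmMain}.a,c pass to the limit, because $m$ is bounded below by part (b). The last claim is the Riemann--Lebesgue lemma.
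\end{proof}

\appendix

\section{The Lee--Yang Inequality}\label{appLY}

We use three classical facts.
\begin{itemize}[leftmargin=*]
\item (Laguerre, see \cite{PS}) For $0<y<1$, the function $\sum_{n\ge0}y^{n(n-1)/2}u^n/n!$ has only real negative zeroes. It is entire of order zero. So it equals $\prod_{i\ge1}(1+\alpha_iu)$ with all $\alpha_i>0$.
\item (Heilmann and Lieb \cite{HL}) Give the edges of a finite graph nonnegative weights, and give its vertices complex weights. Assign to a matching the product of the weights of its edges and of its unmatched vertices. If all vertex weights have positive real part, the sum over all matchings is nonzero.
\item (Gauss--Lucas, see \cite{LS}) If a polynomial has no zeroes in a product of open half planes, then each of its partial derivatives has no zeroes there or vanishes identically.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{propLY}]
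Divide the time circle into intervals of length $\delta$. For the interval at time $t$, use the transfer operator
\[
e^{-\frac{\delta U}2\sum_xn_x(n_x-1)}\ \ e^{\sum_xz'_{x,t}a_x^*}\ \ \mathcal P\ \ e^{\sum_xz_{x,t}a_x}
\]
Here $\mathcal P$ is the second quantization of the matrix $e^{\delta(\Delta+\mu)}$, and $\Delta$ is the restriction to $X'$ of the matrix of the lattice Laplacian. The entries of $e^{\delta(\Delta+\mu)}$ are nonnegative. The physical values of the death fields $z$ and of the birth fields $z'$ are $\delta h$.

At one site, the first factor is $\sum_n\frac{y^{n(n-1)/2}}{n!}\,a^{*n}|0\rangle\langle0|a^n$ with $y=e^{-\delta U}$. By Laguerre's theorem, the coefficient is the $n^{\rm th}$ elementary symmetric function of the $\alpha_i$'s. So each $(x,t)$ may be replaced by channels $i=1,2,\cdots$, each of which is either unused or, with weight $\alpha_i$, absorbs one particle and emits one. For the moment keep only finitely many channels.

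Give each channel an incoming and an outgoing vertex. Join the two by an edge of weight $1/\alpha_i$, which stands for ``unused''. Join the outgoing vertices at each time to the incoming vertices at the next time, with the entries of $e^{\delta(\Delta+\mu)}$ as weights. Give outgoing vertices the weights $z$ and incoming vertices the weights $z'$. By Wick's rule, the trace of the product of the transfer operators is a positive multiple of the sum over the matchings of this bipartite graph. So it is nonzero when all fields have positive real part. It is invariant under $(z,z')\mapsto(\lambda z,\lambda^{-1}z')$.

Forced events are produced by differentiating with respect to the fields. Let $\mathcal Z$ be the derivative that corresponds to $\xi$. We may assume that it is not identically zero. Then it has no zeroes when all fields have positive real part, and the above scaling multiplies it by a power of $\lambda$.

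Let $\varphi$ be real, and set $\mathcal Z(\tau)=\mathcal Z(z=\delta h+\tau\varphi,\ z'=\delta h)$. If $\operatorname{Im}\tau>0$, then scaling by $\lambda=\imath/\tau$ gives all fields positive real part. So the real polynomial $\mathcal Z(\tau)$ has only real zeroes. Hence $\mathcal Z'(0)^2\ge\mathcal Z(0)\mathcal Z''(0)$. This is the claim for the discretized model, since the kernel is real and symmetric.

Now let the number of channels tend to infinity, using monotone convergence. Then let $\delta\to0$. The contribution with $N$ particles at time zero and $r$ unforced births and deaths converges, by the finite dimensional Trotter formula. Uniformly in $\delta$, it is at most
\[
K^{1+N+r}\ \frac{(1+N+r)^{r/2}}{r!}\ e^{-(N-r)_+^2/K}
\]
where $K$ depends on the finite system and on $\xi$. This is summable over $N$ and $r$. So the three partition functions converge to $Z(\xi)$, $Z(\xi;v)$ and $Z(\xi;v,v')$.
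\end{proof}

\section{Large Field Bounds}\label{appLF}

Call a Hamiltonian \emph{admissible} if it has the form
\[
H'=-\sum_{\av{x,y}}t_{xy}(a_x^*a_y+a_y^*a_x)+\sum_x\Big[\tfrac U2n_x(n_x-1)+u_xn_x-h_x(a_x+a_x^*)\Big]
\]
with $1\le t_{xy}\le e^2$, $|u_x|\le2d+2\mu+3$ and $0\le h_x\le4$. The Hamiltonian $H$ has $t_{xy}=1$, $u_x=2d-\mu$ and $h_x=h$. Write $\av{\,\cdot\,}'$ for the Gibbs state of $H'$ at temperature $T$.

\begin{lemma}\label{lemMoments}
\
\begin{enumerate}
\item If $H'$ is admissible, then $\av{(n_x+1)^3}'\le CU^{-3}$ for all $x$.
\item There is a constant $c_0>0$ such that, if $H'=H+\sum_xg_xn_x$ with $0\le g_x\le\mu/4$, then $\av{n_x}'\ge c_0/U$ for all $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For any operator $B$, we have $\av{B^*[H',B]}'\ge T\av{B^*B-BB^*}'$. To see this, use an eigenbasis of $H'$ and the inequality $\beta E\ge1-e^{-\beta E}$. For $B=a_x^2$ it becomes
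\[
2U\av{a_x^{*3}a_x^3}'\le2\sum_{y\sim x}t_{xy}\av{a_x^{*2}a_xa_y}'-(2u_x+U)\av{a_x^{*2}a_x^2}'+2h_x\av{a_x^{*2}a_x}'+T\av{4n_x+2}'
\]
Let $N^3=\max_x\av{(n_x+1)^3}'$. By the Cauchy--Schwarz and H\"older inequalities, the right hand side is at most $CN^2$. Since $(n_x+1)^3\le a_x^{*3}a_x^3+6(n_x+1)^2$, we get $UN^3\le CN^2$.

(b) In a Gibbs state, $\av{[B,[H',B^*]]}'\ge0$. Take $B=\sum_xf(x)a_x$, where $f$ is the normalized Dirichlet ground state of a cube. Choose the side of the cube, depending on $d$ and $\mu$, so that the eigenvalue is at most $\mu/4$. Then
\[
0\le\tfrac\mu4+\tfrac\mu4-\mu+2U\sum_xf(x)^2\av{n_x}'
\]
So every cube of that side contains a site with $U\av{n_x}'\ge\mu/4$.

If $x$ and $y$ are neighbours, the identity $\av{[H',a_y^*a_x]}'=0$ reads
\[
\sum_{z\sim y}\av{a_z^*a_x}'+h\av{a_x}'
=\Big\langle a_y^*\Big[(u_y-u_x+Un_y-Un_x)\,a_x+\sum_{z\sim x}a_z+h\Big]\Big\rangle'
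\]
All terms on the left are nonnegative, by the expansion of \S\ref{secHist}, and one of them is $\av{n_x}'$. By part (a), the right hand side is at most $C(\av{n_y}'/U)^{1/2}$. Hence $U\av{n_y}'\ge c\,(U\av{n_x}')^2$. A bounded number of iterations reaches every site.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propLF}]
The bounds on $\rho$ are contained in Lemma \ref{lemMoments}. For $0\le\theta\le1$, set
\[
F_1=\exp\Big\{\theta\sum_{\square\in\cC}(E_\square+I_\square)\Big\}\qquad\qquad
F_2=\exp\Big\{-\tfrac\mu4\sum_{\square\in\cC}I_\square\Big\}
\]
For either function, $Z\av F=\Tr\prod_{i=1}^Je^{-sH_i}$ with one admissible Hamiltonian $H_i$ for each slot. By H\"older's inequality for traces,
\[
\av F\le\prod_{i=1}^J\Big(\tfrac1Z\Tr e^{-\beta H_i}\Big)^{s/\beta}
\]
Interpolate linearly between $H$ and $H_i$, and differentiate the logarithm of the trace. By Lemma \ref{lemMoments},
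\begin{equation}\label{eqLF}
\av{F_1}\le e^{C_1\theta s|\cC|/U}\qquad\qquad
\av{F_2}\le e^{-c_0\mu s|\cC|/(4U)}
\end{equation}
with a constant $C_1$ that does not depend on $s$. We now fix
\[
c_1=\frac{c_0}6\qquad
s_0=\min\Big\{1,\ \frac{c_1}{2C_1},\ \frac1{100\,d\,T_0}\Big\}\qquad
J=2\Big\lceil\frac\beta{2s_0}\Big\rceil
\]
Then $J\ge100d$ and $s_0/2\le s\le s_0$.

Next, we insert the two forced deaths at $v=(x,t)$. Let $\square$ be the cell at $x$ that begins at $t$. Postpone both deaths to independent uniform times in this cell. No arrival factor decreases, and the exponential factor of the weight is multiplied by at least $e^{-C-2UI_\square}$. The functions $F_1$ and $F_2$ change by bounded factors. Now modify the Hamiltonian of that slot by lowering $u_x$ by $2U$ and raising $h_x$ by $\sqrt U$. The new histories make up the part of the modified trace in which the added field produces exactly two deaths and no births. Hence $\E_vF$ is at most $Cs^{-2}/Z$ times the modified trace. By Lemma \ref{lemMoments}.a, the modification changes the H\"older bound by a bounded factor. So \eqref{eqLF} holds for $\E_v$, with an additional factor $C$.

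Taking $\theta=\lambda U$ gives the first bound of the Proposition. In a poor cell, either $E_\square\ge c_1/U$ or $I_\square\le3c_1s/U=c_0s/(2U)$. One of these alternatives holds for at least half of the cells of $\cC$. For any given such set of cells, Chebyshev's inequality, with $F_1$ at $\theta=1$ or with $F_2$, gives the bound $Ce^{-c|\cC|/U}$. There are at most $2^{|\cC|}$ such sets, and this factor is absorbed when $U$ is small.
\end{proof}

\section{The Steering Sequence}\label{appEta}

\begin{proof}[Proof of Lemma \ref{lemEta}]
As in \cite{HM}, we use coins whose bias fluctuates on all scales. For a positive integer $b$, a \emph{block process of length $b$} is obtained by cutting $\Z$ into intervals of length $b$, with a uniformly random offset, and assigning independent uniform values in $[0,1]$ to the intervals. Let $\zeta^{(i)}$, $i\ge0$, and $\zeta^*$ be independent block processes of lengths $2^i$ and $b=\max\{1,\lfloor2/\kappa\rfloor\}$. Given all of them, let the $\eta_r$'s be independent with
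\[
\mathbf P(\eta_r=1)=\tfrac14\zeta^*_r+\tfrac1{10}\sum_{i\ge0}2^{-i/4}\zeta^{(i)}_r\ <\ 1
\]

(a) Let $n\ge4$. The interval $[-n,-1]$ contains a whole block of $\zeta^{(i)}$ for some $i$ with $2^i\ge n/4$. Condition on the offsets, on all other block values, and on the $\eta_r$'s outside this block. Let $\Sigma$ be the sum of the $\eta_r$'s in the block. The remaining block value adds to each of their biases a number $u$ that is uniform on an interval of length $2^{-i/4}/10$. For every integer $y$,
\begin{align*}
\frac d{du}\Big[\mathbf P_u(\Sigma>y)+\mathbf P_u(\Sigma\ge y)\Big]
&=\sum_r\Big[\mathbf P_u(\Sigma-\eta_r=y)+\mathbf P_u(\Sigma-\eta_r=y-1)\Big]\\
&\ge2^i\ \mathbf P_u(\Sigma=y)
\end{align*}
Integrating over $u$ shows that the conditional probability of $\Sigma=y$ is at most $20\cdot2^{-3i/4}$.

(b) The interval $[-n,-1]$ contains at least $n/b-2\ge c\kappa n-2$ whole blocks of $\zeta^*$. Condition on everything except the values of $\zeta^*$ and $\eta$ on these blocks. Then their sums are independent. Each such sum $\Sigma$ lies in $[0,b]$, and the randomness of $\zeta^*$ alone gives it a variance of at least $b^2/192$. Also $\frac12\le b|\theta|\le\pi$. If $\Sigma'$ is an independent copy of $\Sigma$, then
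\[
\big|\mathbf Ee^{\imath\theta\Sigma}\big|^2=\mathbf E\cos\theta(\Sigma-\Sigma')\le1-\tfrac4{\pi^2}\,\theta^2\operatorname{Var}\Sigma\le1-c
\]
Multiply these bounds over the blocks.
\end{proof}

\end{document}
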